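# Differentially Private Shortest Path Distances at the Discrepancy Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the release of shortest path distances in a public graph with $n$ vertices, $m$ edges and private edge weights. Hereditary discrepancy forces additive error $\tilde\Omega(m^{1/4})$, already when $m=O(n)$. The best general upper bound we are aware of is $\tilde O(\sqrt n)$, even for such sparse graphs. We give an $(\varepsilon,\delta)$-differentially private mechanism that releases all distances with error $\tilde O(m^{1/4})$. This determines the optimal error as a function of the number of edges, up to logarithmic factors.

The main ingredient is a mechanism that releases all distances from one source, in any graph, with polylogarithmic error and pure privacy. It also gives the optimal errors $\tilde\Theta(k^{1/4})$ for $k$ prescribed pairs and $\tilde\Theta(\sqrt s)$ for $s$ sources. For graphs of any density, we improve the all-pairs error from $\tilde O(n^{1/2})$ to $\tilde O(n^{1/3})$ under approximate privacy, and from $\tilde O(n^{2/3})$ to $\tilde O(n^{1/2})$ under pure privacy.

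Our approach resembles the recursive decomposition that Nikolov, Talwar and Zhang used for linear queries. These mechanisms take exponential time, but error $n^{1/3+o(1)}$ is achievable in polynomial time.

## 1 Introduction

A road map is public, while travel times on its roads are measured from the movements of individuals. Sealfon [Sea16] modeled this by a public graph $G$ with private weights $w\in\mathbb R_{\ge0}^m$. Two weight vectors are *neighbors* if $\|w-w'\|_1\le1$. A mechanism $\mathcal M$ is $(\varepsilon,\delta)$-differentially private (DP) [DMNS06] if
$$\Pr[\mathcal M(w)\in S]\le e^\varepsilon\Pr[\mathcal M(w')\in S]+\delta$$
for all neighbors and all events $S$. When $\delta=0$ it is $\varepsilon$-DP, or *pure*. The task is to estimate the distances $d_w(x,y)$, and the *error* is the largest additive error over the pairs reported.

Perturbing each weight gives error $\tilde O(n)$. Chen et al. [CGK+23] and Fan, Li and Li [FLL22] reduced this to $\tilde O(\sqrt n)$. Chen et al. also obtained $\tilde O(n^{2/3})$ under pure privacy and proved a lower bound of $\Omega(n^{1/6})$. Bodwin et al. [BDG+24] raised the lower bound to $\tilde\Omega(n^{1/4})$ by determining the hereditary discrepancy of systems of unique shortest paths.

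For linear queries, this would end the matter: Nikolov, Talwar and Zhang [NTZ13] showed that hereditary discrepancy determines the optimal error up to logarithmic factors. Distances are only piecewise linear. The matrix of shortest paths depends on the private weights, so noise cannot be tailored to it.

**Question 1.** *Can the discrepancy lower bound for distances be attained, although the shortest paths are private?*

The difficulty already appears with one source. Its shortest paths form a tree, and a *public* tree admits polylogarithmic error [Sea16].

**Question 2.** *Can the distances from one source be released with polylogarithmic error in every graph?*

**Question 3.** *Can the bounds $\tilde O(\sqrt n)$ and $\tilde O(n^{2/3})$ be improved for graphs of arbitrary density?*

### 1.1 Results

We answer Question 1 with error measured in terms of the number of edges, and we answer Questions 2 and 3. Graphs may be directed or undirected. Throughout, $0<\varepsilon\le1$ and $0<\delta\le1/2$. Every upper bound holds with probability at least $1-\delta$; for pure mechanisms this is the only role of $\delta$. The notation $\tilde O$ hides powers of $\log(n/\delta)$.

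**Theorem 1.** *For every graph with $m$ edges, an $(\varepsilon,\delta)$-DP mechanism releases all distances with error $O(m^{1/4}\log^{10}(n/\delta)/\varepsilon)$.*

**Theorem 2.** *For every graph and every source, an $\varepsilon$-DP mechanism releases all distances from the source with error $O(\log^6 n\cdot\log(n/\delta)/\varepsilon)$.*

**Theorem 3.** *Under $(\varepsilon,\delta)$-DP, the distances of any $k$ public pairs can be released with error $\tilde O(k^{1/4}/\varepsilon)$, and all distances from $s$ public sources with error $\tilde O(\sqrt s/\varepsilon)$.*

Theorems 1 and 3 are optimal up to logarithmic factors (Section 2.3). In particular, the worst-case error over graphs with $\tilde O(n)$ edges is $\tilde\Theta(n^{1/4}/\varepsilon)$.

**Theorem 4.** *For every graph, all distances can be released with error $\tilde O(n^{1/3}/\varepsilon)$ under $(\varepsilon,\delta)$-DP, and with error $\tilde O(\sqrt n/\varepsilon)$ under $\varepsilon$-DP.*

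For dense graphs we do not close the gap between $n^{1/4}$ and $n^{1/3}$. The mechanisms above take exponential time. Our last two results concern efficiency and multiplicative error.

**Theorem 5.** *A polynomial-time $(\varepsilon,\delta)$-DP mechanism releases all distances with error $\tilde O(n^{1/3}2^{O(\sqrt{\log n})}/\varepsilon)$.*

**Theorem 6.** *Fix $\gamma\in(0,1]$. For every undirected graph, an $\varepsilon$-DP mechanism outputs $\hat d$ such that, for all pairs,*
$$d_w\le\hat d\le(1+\gamma)d_w+\tilde O\big(2^{O_\gamma(\sqrt{\log n})}/\varepsilon\big).$$

The mechanisms of [CGK+23] have polynomial additive error even when a large constant stretch is allowed.

### 1.2 Techniques

For a query matrix $A$, the mechanism of [NTZ13] splits the sensitivity body $AB_1$ into short and long directions. Noise handles the short directions. The long directions are fewer, and are treated recursively. For sparse inputs, the noisy answer is then replaced by a nearby feasible one.

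Our mechanism has a similar outline, with a different decomposition. If $A_w$ is the matrix of shortest paths at $w$, its long columns are the edges that carry many paths. We cannot publish these edges, or an ellipsoid enclosing $A_wB_1$. We can, however, privately select a few *hubs*, vertices that lie almost on these paths. For $k$ pairs, about $\sqrt k$ hubs leave a remainder whose columns have length at most about $k^{1/4}$. The remainder receives Gaussian noise, and each hub requires two single-source computations. To pass from $k$ pairs to all pairs, we fit weight vectors to $\tilde O(m)$ noisy answers and boost.

The single-source problem is solved by halving. Paths that use each edge fewer than $2b$ times can be cut at few vertices so that their final segments use each edge fewer than $b$ times. The exponential mechanism selects the cut vertices together with estimates of their distances. Its score has sensitivity $O(b)$, and for $k$ paths there are at most $k/b$ vertices to select. The factors of $b$ cancel, so the loss per path is polylogarithmic at every level. The score also gains nothing from underestimating a distance, which keeps all estimates valid upper bounds.

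### 1.3 Related Work

The closest works are [Sea16, CGK+23, FLL22, BDG+24]. Deng et al. [DGUW23] obtain error $\tilde O(n^{1/4})$ for sums along *public* shortest paths. A preprint of Campbell and Zhu [CZ24] announced a similar bound for private distances. To our knowledge it was withdrawn because it treated shortest path trees as public. On a path, the single-source problem is private prefix summation, so some logarithmic error is necessary in Theorem 2; see [BDL26, HL26] for tight bounds.

Several of our tools are borrowed.

- The exponential mechanism is due to McSherry and Talwar [MT07].
- Hub selection is a form of private greedy covering [GLM+10].
- Capacitated flows were used to limit sensitivity by Kasiviswanathan et al. [KNRS13].
- Section 3.3 adapts boosting for queries [DRV10] and the sparse vector idea [DNR+09, RR10, HR10]. Those methods pay $\sqrt k$ to find $k$ badly answered queries, whereas we pay $k^{1/4}$.
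- The reduction to random terminals in Section 5 is from [CGK+23, FLL22].
- Section 6.2 uses random sets and ball growing in the manner of Bourgain's embedding [Bou85].

**Roadmap.** Section 2 contains preliminaries. Section 3 derives Theorems 1 and 3 from Theorem 2, which Section 4 proves independently. Section 5 proves Theorem 4, and Section 6 proves Theorems 5 and 6.

## 2 Preliminaries

We write $x_+=\max\{x,0\}$ and $\lambda=C_0\ln(n/\delta)$, where $C_0$ is a large absolute constant. An event holds *whp* if it fails with probability at most $(n\lambda)^{O(1)}e^{-\Omega(\lambda)}$, with implied constants independent of $C_0$. Each proof uses $(n\lambda)^{O(1)}$ such events. For large $C_0$, they hold together with probability at least $1-\delta/2$.

### 2.1 Distances

Graphs have no parallel edges. Paths are simple, respect edge directions, and may consist of one vertex. Reachability is public, so a *pair* always means $q=(x,y)$ with $y$ reachable from $x$. If $P$ and $P'$ are shortest paths for $q$ under $w$ and $w'$, then
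$$|d_w(q)-d_{w'}(q)|\le\sum_{e\in P\cup P'}|w_e-w'_e|.\tag{1}$$
Thus each distance has *sensitivity* 1: it changes by at most 1 between neighbors.

The *detours* of $q=(x,y)$ through a vertex $v$ and through a set $H$ are
$$\pi_q(v)=d_w(x,v)+d_w(v,y)-d_w(x,y),\qquad \pi_q(H)=\min_{v\in H}\pi_q(v),$$
with $\pi_q(\emptyset)=\infty$. A detour is either infinite for every $w$ or has sensitivity at most 3.

### 2.2 Differential Privacy

Adding Laplace noise of scale $S/\eta$ to a vector of $\ell_1$ sensitivity $S$ is $\eta$-DP [DMNS06].

Let $\Psi_w$ be a score of sensitivity $S$ on a finite set, and let $\nu$ be public positive weights on that set. The *exponential mechanism* picks $z$ with probability proportional to $\nu(z)\exp(\eta\Psi_w(z)/2S)$, and it is $\eta$-DP [MT07]. With $n$ candidates and constant $\nu$, its score is whp within $2S\lambda/\eta$ of the maximum.

For composition, we give an $\eta$-DP step the *cost* $\eta^2/2$. A *Gaussian step* adds independent $N(0,\sigma^2)$ noise to the coordinates of a statistic $F$ and declares a bound $S$. Its cost is $S^2/2\sigma^2$. It is *sound at $w$* if $\|F(w)-F(w')\|_2\le S$ for all neighbors $w'$ of $w$.

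**Lemma 7.** *Consider adaptively chosen steps with prescribed costs, whose sum $\rho$ is at most $\varepsilon^2/(9\ln(2/\delta))$. Suppose that on each input $w$, with probability at least $1-\delta/2$, all Gaussian steps performed are sound at $w$. Then the composition is $(\varepsilon,\delta)$-DP.*

*Proof.* Fix neighbors $w,w'$. Modify the run on $w$ so that any unsound step uses $F(w')$ in place of $F(w)$. This changes its law by at most $\delta/2$ in total variation.

Compare the modified run with the run on $w'$. By Bun and Steinke [BS16], each step has Rényi divergence of order $a>1$ at most $a$ times its cost, and these bounds add under adaptive composition. They also show that a bound $a\rho$ for all $a>1$ implies the privacy inequality with parameters $(\rho+2\sqrt{\rho\ln(2/\delta)},\,\delta/2)$. The first parameter is at most $\varepsilon$. ∎

### 2.3 Noise Lower Bounds

The next statement is essentially the lower bound of [BDG+24]. We need to track edges, pairs and sources, so Appendix A gives a proof.

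**Proposition 8.** *For every sufficiently large $\ell$ there is a graph with $O(\ell^2)$ vertices and edges, and a set of $\ell^2$ pairs with $\ell$ distinct sources, with the following property. If $\delta\le\varepsilon/100$ and an $(\varepsilon,\delta)$-DP mechanism has error at most $\alpha$ on these pairs with probability $0.9$ for every $w$, then $\alpha=\Omega(\sqrt\ell/(\varepsilon\log\ell))$. The graph may be taken directed or undirected.*

## 3 Algorithms for Approximate Privacy

### 3.1 The Hub Decomposition Algorithm

Let $Q$ be a public set of pairs. Each $q\in Q$ has a public 1-Lipschitz function $\phi_q:\mathbb R\to[0,\infty)$, and we wish to estimate every $\phi_q(d_w(q))$. Call $q$ *active* if this value is positive. The set of active pairs is private.

> **Algorithm 1: Hub Decomposition**
>
> *Public:* $Q$, the functions $\phi_q$, integers $k,c\ge1$, and $\eta\in(0,1]$. *Private:* $w$.
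>
> 1. Set $\zeta=6\lambda/\eta$ and $T=\zeta+4$. For $H\subseteq V$ and $v\in V$, let $g(H,v)$ be the $c$-th largest of the numbers
> $$\mu_q(H,v)=\big(\min\{\phi_q(d_w(q)),\ \pi_q(H)-T,\ T-\pi_q(v)\}\big)_+,\qquad q\in Q.$$
> If $|Q|<c$, let $g=0$.
> 2. Start with $H=\emptyset$. In each of $\lfloor k/c\rfloor+1$ rounds, choose $v$ by the $\eta$-DP exponential mechanism with score $g(H,v)$, and add it to $H$.
> 3. Call a subroutine, with a public error bound $\alpha$, for estimates $\hat d(x,a)$ and $\hat d(a,y)$ for all $(x,y)\in Q$ and $a\in H$.
> 4. For $q=(x,y)$, set
> $$u_q=\min_{a\in H}\big(\hat d(x,a)+\hat d(a,y)\big)-2\alpha-2T,\qquad F_q(w)=\big(\phi_q(\min\{d_w(q),u_q\})-T\big)_+.$$
> 5. Output $F(w)$ plus $N(0,\eta^{-2})$ noise in each coordinate, declaring the bound $\sqrt c$.

The score $g$ has sensitivity at most 3. Apart from the subroutine, the algorithm runs in polynomial time and has cost $(\lfloor k/c\rfloor+1+c)\eta^2/2$.

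**Lemma 9.** *Suppose at most $k$ pairs are active and the subroutine whp has error at most $\alpha$. Then whp Step 5 is sound at $w$, and the output has error at most $4\alpha+O(\lambda/\eta)$.*

*Proof.* Whp every round selects a vertex whose score is within $\zeta$ of the maximum. When the selected score is positive, at least $c$ active pairs pass from $\pi_q(H)>T$ to $\pi_q(H)<T$. This happens in at most $\lfloor k/c\rfloor$ rounds, so in some round the maximum score is at most $\zeta$. Scores do not increase as $H$ grows. Hence the final $H$ satisfies
$$|\{q:\mu_q(H,v)>\zeta\}|<c\quad\text{for every }v.\tag{2}$$
The accuracy of the subroutine gives
$$d_w(q)-4\alpha-2T\le u_q\le d_w(q)+\pi_q(H)-2T.\tag{3}$$
By the left inequality, $|F_q(w)-\phi_q(d_w(q))|\le4\alpha+3T$. The Gaussian noise is whp at most $\lambda/\eta$ in every coordinate. This proves the error bound.

For soundness, note that the $u_q$ are fixed by earlier outputs. Let $w'$ be a neighbor of $w$, and suppose $F_q(w)\ne F_q(w')$. Then $\min\{d_w(q),d_{w'}(q)\}<u_q$, which has two consequences.

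- We have $d_w(q)<u_q+1$, so (3) gives $\pi_q(H)-T>T-1$.
- Both $\min\{d_w(q),u_q\}$ and $\min\{d_{w'}(q),u_q\}$ lie within 1 of $d_w(q)$. At one of them $\phi_q$ exceeds $T$, so $\phi_q(d_w(q))>T-1$.

Fix shortest paths $P_q$ and $P'_q$ under $w$ and $w'$. A vertex $v$ on either path has $\pi_q(v)\le3$. Together with the two consequences, this gives $\mu_q(H,v)>\zeta$.

Let $Q_e$ be the set of pairs with $F_q(w)\ne F_q(w')$ and $e\in P_q\cup P'_q$. Applying (2) to an endpoint of $e$ shows $|Q_e|<c$. Since $F_q$ is a 1-Lipschitz function of the distance, (1) yields
$$\|F(w)-F(w')\|_2\le\sum_e|w_e-w'_e|\,\|\mathbf 1_{Q_e}\|_2\le\sqrt c.\qquad∎$$

### 3.2 The Sparse Case: Few Active Pairs

**Lemma 10.** *There is a procedure of cost at most $4\lceil\sqrt k\rceil\eta^2$ with the following guarantee. If at most $k$ pairs are active, then whp its Gaussian step is sound and it estimates every $\phi_q(d_w(q))$ within $\Delta=C\lambda^7/\eta$, where $C\ge1$ is an absolute constant.*

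*Proof.* Run Algorithm 1 with $c=\lceil\sqrt k\rceil$, so that there are at most $c+1$ hubs. In Step 3, apply Theorem 2 with parameter $\eta$ from each hub, in $G$ and in its reversal. Then $\alpha=O(\lambda^7/\eta)$. The total cost is at most $(3(c+1)+c)\eta^2/2\le4c\eta^2$. ∎

*Proof of Theorem 3.* For $k$ pairs, use Lemma 10 with $\phi_q(x)=x_+$ and $\eta=\Theta(\varepsilon/(k^{1/4}\sqrt\lambda))$. For $s$ sources, apply Theorem 2 to each with $\eta=\Theta(\varepsilon/\sqrt{s\lambda})$. Lemma 7 gives privacy in both cases. ∎

### 3.3 All Pairs: Fitting Weights to Noisy Answers

Let $Q$ contain all pairs, and abbreviate $d_q=d_w(q)$. With $\Delta$ as in Lemma 10, set
$$\kappa=4\big(m\ln(4n\lambda+1)+\lambda\big),\qquad k=\lceil2\kappa\rceil,\qquad Z_i=n^2(5/4)^i,\qquad \tau_i=3i\Delta.$$
Let $R$ be the least odd integer that is at least $12\log_2n$. Given weight vectors $y^1,\dots,y^i$, define
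$$e^i_q(x,\tau)=|\{j\le i:|d_{y^j}(q)-x|>\tau\}|.$$

> **Algorithm 2: All-Pairs Mechanism**
>
> *Public:* $G$ and $\eta\in(0,1]$. *Private:* $w$.
>
> 1. Release $\tilde w$, obtained by adding Laplace noise of scale $1/\eta$ to $w$. Let $\mathcal Y$ be the set of nonnegative $y\in(n\eta)^{-1}\mathbb Z^m$ with $\|y-\tilde w\|_\infty\le2\lambda/\eta$.
> 2. For $i=0,\dots,R-1$:
>    - (a) Draw fresh independent uniform numbers $\xi_q\in[0,1]$. Form the public sets $I_q=\{x\in\mathbb R:\xi_q\le\kappa\,2^{e^i_q(x,\tau_{i+1})}/Z_i\}$.
>    - (b) Apply Lemma 10 to $Q$ with $\phi_q(x)=(3\Delta-\operatorname{dist}(x,I_q))_+$, which is zero if $I_q$ is empty. Let $Q'$ be the set of pairs whose estimate is at least $2\Delta$.
>    - (c) Apply Lemma 10 to $Q'$ with $\phi_q(x)=x_+$, obtaining estimates $z_q$.
>    - (d) Choose $y^{i+1}\in\mathcal Y$ with $|d_{y^{i+1}}(q)-z_q|\le2\Delta$ for all $q\in Q'$. If there is none, take $y^{i+1}=0$.
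> 3. For each $q$, output the median of $d_{y^1}(q),\dots,d_{y^R}(q)$.

**Lemma 11.** *Whp, every call to Lemma 10 has at most $k$ active pairs, and for all $0\le i\le R$,*
$$\sum_q2^{e^i_q(d_q,\tau_i)}\le Z_i.\tag{4}$$

*Proof.* We have $|\mathcal Y|\le(4n\lambda+1)^m$. Whp $\mathcal Y$ contains the vector $y^*$ obtained by rounding $w$ down to the grid. All its distances are within $1/\eta\le\Delta$ of the true ones.

Inequality (4) holds for $i=0$. Assume it for $i$, and condition on the earlier rounds.

*Few pairs are active.* If $q$ is active in (b), some $x\in I_q$ has $|x-d_q|<3\Delta$. Then $e^i_q(d_q,\tau_i)\ge e^i_q(x,\tau_{i+1})$, and so
$$\xi_q\le\kappa\,2^{e^i_q(d_q,\tau_i)}/Z_i.$$
These events are independent, and by (4) their probabilities sum to at most $\kappa$. By the Chernoff bound, at most $k$ of them occur, except with probability $e^{-\kappa/3}$.

Call $q$ *drawn* if $d_q\in I_q$. By Lemma 10, whp $Q'$ contains every drawn pair and only active pairs. Thus $|Q'|\le k$, and (c) whp has error at most $\Delta$. The vector $y^*$ is then feasible in (d), and $y^{i+1}$ has error at most $3\Delta$ on every drawn pair.

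*The fit generalizes.* Put $\omega_q=2^{e^i_q(d_q,\tau_{i+1})}$. By (4), $\sum_q\omega_q\le Z_i$. Pairs are drawn independently, with probabilities $\min\{1,\kappa\omega_q/Z_i\}$.

For $y\in\mathcal Y$, let $B_y=\{q:|d_y(q)-d_q|>3\Delta\}$. If $\omega(B_y)>Z_i/4$, the probability that no pair of $B_y$ is drawn is at most $e^{-\kappa/4}$. Since $|\mathcal Y|e^{-\kappa/4}\le e^{-\lambda}$, a union bound shows that whp $\omega(B_{y^{i+1}})\le Z_i/4$. As $\tau_{i+1}\ge3\Delta$, we conclude that
$$\sum_q2^{e^{i+1}_q(d_q,\tau_{i+1})}\le\sum_q\omega_q+\omega(B_{y^{i+1}})\le Z_{i+1}.\qquad∎$$

*Proof of Theorem 1.* The total cost is $O(R\sqrt k\,\eta^2)=O(m^{1/2}\lambda^{3/2}\eta^2)$. By Lemmas 10 and 11, whp every Gaussian step is sound. Lemma 7 therefore gives privacy for a suitable $\eta=\Theta(\varepsilon/(m^{1/4}\lambda^{5/4}))$.

By (4), every pair satisfies
$$e_q^R(d_q,\tau_R)\le2\log_2n+R\log_2(5/4)<R/2.$$
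The median thus has error at most $\tau_R=3R\Delta=O(m^{1/4}\lambda^{10}/\varepsilon)$. ∎

## 4 Results for Pure Privacy

We now prove Theorem 2. Fix a source $s$, delete the vertices it cannot reach, and write $d(v)=d_w(s,v)$. A vector $U\in\mathbb R^V$ is *$\Gamma$-accurate* if $U_s=0$ and $d\le U\le d+\Gamma$. The mechanism maintains a public vector $U$ and only ever decreases it. For an accurate $U$ and any path $P$ from $a$ to $t$,
$$U_a+w(P)\ge d(t).\tag{5}$$

### 4.1 Routings and Their Decomposition

A *routing* is a set of paths with distinct last vertices. Its *congestion* is the largest number of its paths that use one edge. Given $B\in\mathbb R^V$, a path $P$ from $a$ to $t$ has *value* $B_t-U_a-w(P)$. Let $W_c(U)$ be the largest total value of a routing with congestion at most $c$.

In Sections 4.1 and 4.2 we assume that $U$ is $\Gamma$-accurate and that at most $k$ vertices satisfy $B_t>d(t)$. By (5), a routing has at most $k$ paths of positive value. Using shortest paths from $s$ in the first case and one-vertex paths in the second, we get
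$$W_c(U)=\sum_t(B_t-d(t))_+\ \text{ for }c\ge k,\qquad W_0(U)=\sum_t(B_t-U_t)_+.\tag{6}$$
We will lower the congestion to zero while losing little value.

Fix an integer $b\ge1$. A *marked routing* is a routing of congestion at most $2b-1$ with one marked vertex on each path. The mark splits $P$ into a prefix $P^-$ and a suffix $P^+$. We require the suffixes to have congestion at most $b-1$.

**Lemma 12.** *There are a marked routing of value $W_{2b-1}(U)$ and a set $H$ of at most $k/b$ vertices, such that every path is marked at its first vertex or at a vertex of $H$.*

*Proof.* Among the optimal routings with at most $k$ paths, take one with the fewest edges, counted with multiplicity. Orient its edges as they are traversed.

These arcs contain no directed cycle. Otherwise, delete one copy of such a cycle. By flow decomposition, the remaining arcs contain paths with the same multiset of first vertices and the same set of last vertices. The value does not decrease, the congestion does not increase, and fewer edges are used. This is a contradiction.

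Process the vertices in reverse topological order. If at least $b$ unmarked paths contain the current vertex $v$, put $v$ in $H$ and mark all those paths at $v$. At the end, mark each remaining path at its first vertex. Each vertex of $H$ marks at least $b$ paths, so $|H|\le k/b$.

Consider the paths whose suffixes use an arc $(x,y)$. They contain $y$ and were still unmarked after $y$ was processed. Hence there are fewer than $b$ of them. By acyclicity, an undirected edge is used in only one direction. ∎

### 4.2 Halving the Congestion

For $z\in\mathbb R^V$ define
$$\Psi_w(z)=\max\sum_P\Big(B_t-\max\{z_v,\ U_a+w(P^-)\}-w(P^+)\Big).$$
The maximum is over marked routings, and $a,v,t$ denote the first, marked and last vertices of $P$.

> **Algorithm 3: Congestion Halving**
>
> *Public:* $U$, $B$, integers $b,J\ge1$, and $\Gamma>0$. *Private:* $w$.
>
> 1. Set $\sigma=\Gamma/J$ and $\eta=8\lambda J/\sigma$.
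> 2. Sample $j\in\{0,\dots,J\}^V$ with probability proportional to
> $$\exp\Big(\frac{\eta}{4b}\Psi_w(U-\sigma j)-\lambda\|j\|_1\Big).$$
> 3. Put $z=U-\sigma j$, and output $U'_v=\min\{U_v,z_v+\sigma\}$ for each $v$.

**Lemma 13.** *Algorithm 3 is $\eta$-DP for all public inputs, accurate or not.*

*Proof.* The family of marked routings does not depend on $w$. For a fixed marked routing, the sum changes by at most $\sum_P\sum_{e\in P}|w_e-w'_e|\le2b$ between neighbors. So $\Psi$ has sensitivity at most $2b$, and Step 2 is an exponential mechanism. ∎

**Lemma 14.** *If $b\le k$, then whp $U'$ is $\Gamma$-accurate and*
$$W_{b-1}(U')\ge W_{2b-1}(U)-2k\sigma.$$

*Proof.* By (5), $U_a+w(P^-)\ge d(v)$. Hence $\Psi_w(z)$ depends on $z$ only through the coordinatewise maximum of $z$ and $d$.

Suppose an outcome has $U'_v<d(v)$. Then $z_v+\sigma<d(v)$ and $j_v\ge1$. Decreasing $j_v$ by one leaves $\Psi_w$ unchanged, so it multiplies the probability of the outcome by $e^\lambda$. This map is injective, and therefore $\Pr[U'_v<d(v)]\le e^{-\lambda}$. Thus whp $d\le U'\le U$, which proves accuracy.

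Next take $H$ from Lemma 12, and let $j^*=J\mathbf 1_H$ and $z^*=U-\sigma j^*$. Then $z^*\le U$ everywhere, and $z^*_v=U_v-\Gamma\le d(v)$ on $H$. The marked routing of that lemma shows $\Psi_w(z^*)\ge W_{2b-1}(U)$.

We have $\sum_je^{-\lambda\|j\|_1}\le(1-e^{-\lambda})^{-n}\le2$. Comparing with the probability of $j^*$, we find that, except with probability $2e^{-\lambda}$,
$$\Psi_w(z)\ge\Psi_w(z^*)-\frac{4b\lambda}{\eta}\big(J|H|+1\big)\ge W_{2b-1}(U)-\frac{8\lambda Jk}{\eta}=W_{2b-1}(U)-k\sigma.$$

Finally, take a marked routing attaining $\Psi_w(z)$ and discard its nonpositive terms. Each remaining path has $B_t>U_a+w(P)\ge d(t)$, so at most $k$ remain. Their suffixes form a routing of congestion at most $b-1$. Since $U'_v\le z_v+\sigma$, its value with respect to $U'$ is at least $\Psi_w(z)-k\sigma$. ∎

### 4.3 The Single-Source Mechanism

Let $L=\lceil\log_2n\rceil+1$ and $J=8L^2$.

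> **Algorithm 4: Error Halving**
>
> *Public:* $U$ and $\Gamma$. *Private:* $w$.
>
> 1. Set $\sigma=\Gamma/J$ and $\tau=0$.
> 2. For $k=2^{L-1},2^{L-2},\dots,1$, perform the following *phase*:
>    - (a) Set $B=U-\tau\mathbf 1$.
>    - (b) For $b=k,k/2,\dots,1$, replace $U$ by the output of Algorithm 3, keeping $B$ fixed.
>    - (c) Increase $\tau$ by $4L\sigma$.
> 3. Output $U$.

**Lemma 15.** *Algorithm 4 is $(512\lambda L^6/\Gamma)$-DP. If its input is $\Gamma$-accurate, then whp its output is $\Gamma/2$-accurate.*

*Proof.* There are at most $L^2$ calls to Algorithm 3. Each is private with parameter $8\lambda J^2/\Gamma=512\lambda L^4/\Gamma$, and these parameters add.

We claim that, at the start of phase $k$, at most $k$ vertices have $U_t>d(t)+\tau$. This holds at first, since $2^{L-1}\ge n$. Assume it for phase $k$, and let $U'$ be the vector at the end of that phase. Chaining Lemma 14 through the congestions $2k-1,k-1,\dots,1,0$ and using (6), we obtain whp
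$$\sum_t\Big((B_t-d(t))_+-(B_t-U'_t)_+\Big)\le2Lk\sigma.$$
Every term is nonnegative, because $U'\ge d$.

Suppose $U'_t>d(t)+\tau+4L\sigma$. Then $B_t\ge U'_t-\tau>d(t)+4L\sigma$, and the term for $t$ equals $\min\{B_t,U'_t\}-d(t)>4L\sigma$. At most $k/2$ vertices can have this property, which proves the claim.

After phase $k=1$ no such vertex remains, and $\tau=4L^2\sigma=\Gamma/2$. ∎

*Proof of Theorem 2.* Add Laplace noise of scale $2n/\varepsilon$ to each distance, shift the results up by $2n\lambda/\varepsilon$, and set $U_s=0$. This is $\varepsilon/2$-DP, and whp $U$ is $\Gamma_0$-accurate for $\Gamma_0=4n\lambda/\varepsilon$.

Run Algorithm 4 with $\Gamma=\Gamma_0,\Gamma_0/2,\dots$ for as long as $\Gamma\ge\Gamma_*=2048\lambda L^6/\varepsilon$. There are at most $L$ runs. Their privacy parameters form a geometric series with sum at most $\varepsilon/2$. Whp the final error is at most $\Gamma_*$. ∎

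## 5 Universal Bounds

We turn to bounds that depend only on $n$. They use the following known reduction.

**Lemma 16** ([CGK+23, FLL22]). *Let $X$ consist of $s=\lceil\lambda n/h\rceil$ independent uniformly random vertices. Given estimates of the distances within $X$ with error $\alpha$, one further polynomial-time $\varepsilon/2$-DP step whp gives all distances with error $\alpha+4h\lambda/\varepsilon$.*

*Proof.* Add Laplace noise of scale $2/\varepsilon$ to the weights, and replace negative results by zero. Whp each weight has error at most $2\lambda/\varepsilon$. Let $\tilde d$ be the noisy distance over paths with at most $h$ edges. Output
$$\min\Big\{\tilde d(x,y),\ \min_{a,b\in X}\big(\tilde d(x,a)+\hat d(a,b)+\tilde d(b,y)\big)\Big\}.$$
Every candidate is at least $d_w(x,y)-\alpha-4h\lambda/\varepsilon$.

For the other direction, fix a shortest path from $x$ to $y$. If it has at most $h$ edges, the first candidate is accurate enough. Otherwise, whp $X$ meets both its first $h$ and its last $h$ vertices. Take $a$ and $b$ to be its first and last vertices in $X$. ∎

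*Proof of Theorem 4.* Under approximate privacy, Theorem 3 gives $\alpha=\tilde O(\sqrt s/\varepsilon)$, and we take $h=\lceil n^{1/3}\rceil$. Under pure privacy, apply Theorem 2 from each vertex of $X$ with parameter $\varepsilon/(2s)$. This gives $\alpha=\tilde O(s/\varepsilon)$, and we take $h=\lceil\sqrt n\rceil$. ∎

## 6 Extensions

### 6.1 A Polynomial-Time Mechanism

Algorithm 1 can serve as its own subroutine, which avoids Theorem 2.

*Proof of Theorem 5.* Take $X$ and $s$ from Lemma 16 with $h=\lceil n^{1/3}\rceil$, and put $s_0=\min\{s,n\}$. Set
$$D=\lceil\sqrt{\log_2n}\rceil,\quad p=(D+1)s_0,\quad c=2^{D+2}p,\quad k_i=2ps_i,\quad s_{i+1}=\lfloor k_i/c\rfloor+1.$$
Then $s_{i+1}\le\max\{1,s_i/2^D\}$, so $s_D=1$.

Let $H_0=X$. Let $Q_i$ consist of the pairs with one end in $H_i$ and the other in $H_0\cup\dots\cup H_i$. For $i<D$, run Algorithm 1 on $Q_i$ with parameters $k_i,c,\eta$ and $\phi_q(x)=x_+$, and call its hub set $H_{i+1}$. By induction, $|H_i|\le s_i$ and $|Q_i|\le k_i$.

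The estimates needed in Step 3 concern pairs in $Q_{i+1}$, and we obtain them recursively. At the last level $|Q_D|\le c$, so we add $N(0,\eta^{-2})$ noise directly.

The total cost is $O(Dc\eta^2)$. By Lemma 9, whp all Gaussian steps are sound and the error on $Q_0$ is $O(4^D\lambda/\eta)$. Lemma 7 permits $\eta=\Theta(\varepsilon/\sqrt{Dc\lambda})$. The error within $X$ is therefore $\tilde O(2^{O(D)}\sqrt s/\varepsilon)$, and Lemma 16 finishes the proof. ∎

### 6.2 Multiplicative Approximation

*Proof of Theorem 6.* It suffices to obtain stretch $1+4\gamma$. Let $D=\lceil\sqrt{\log_2n}\rceil$ and $\Lambda=n^{1/D}$. Label the vertices by distinct $L$-bit strings, with $L$ as in Section 4.3.

*The mechanism.* For each rate $2^{-1},\dots,2^{-L}$, sample $\lceil\Lambda\lambda\rceil$ random vertex sets at that rate. For each sampled set $S$ and each bit position $i$, split $S$ into $S_{i,0}$ and $S_{i,1}$ by bit $i$. Estimate the distances from each part using Theorem 2, with a new source joined to the part by edges of weight zero. Also estimate $w$ with Laplace noise. Dividing $\varepsilon$ equally among these $O(\Lambda\lambda^3)$ steps gives error $\alpha=\tilde O(\Lambda/\varepsilon)$ whp.

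Say that $v$ *recognizes* $a\in S$ if $\hat d(S_{i,a_i},v)<\hat d(S_{i,1-a_i},v)-2\alpha$ for every $i$. A point of $S$ nearest to $v$ then agrees with $a$ in every bit, so it is $a$. We thus obtain an estimate in $[d_w(a,v),d_w(a,v)+2\alpha]$. Conversely, $v$ recognizes $a$ whenever all other points of $S$ are farther from $v$ by more than $4\alpha$.

Form a graph from these estimated edges and the original edges, giving each original edge a weight in $[w_e,w_e+2\alpha]$. Output its distances $\hat d$. Then $\hat d\ge d_w$.

*The upper bound.* Let $r_j=\alpha(4/\gamma)^j$, and let $N(u,r)$ be the ball of radius $r$ about $u$. Since $4r_j=\gamma r_{j+1}$, each $u$ has a radius $r\in\{r_1,\dots,r_D\}$ with
$$|N(u,4r)|\le\Lambda|N(u,\gamma r)|.$$
Consider a set sampled at a rate within a factor 2 of $1/(2|N(u,4r)|)$. With probability $\Omega(1/\Lambda)$, it has exactly one point $a$ in $N(u,4r)$, and $a\in N(u,\gamma r)$. Whp such a set is sampled for every $u$.

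Each $v\in N(u,r)$ is within $2r$ of $a$ and farther than $3r$ from the other sampled points. As $r\ge4\alpha$, it recognizes $a$. Hence
$$\hat d(u,v)\le d_w(u,v)+2\gamma r+4\alpha\le d_w(u,v)+3\gamma r.$$

Now follow a shortest path. From the current vertex $u$, jump to the last vertex of the path in $N(u,r)$, and take one more edge if any remains. A complete move advances by more than $r$ and loses at most $4\gamma r$. A final incomplete move loses at most $3\gamma r_D$. Thus $\hat d\le(1+4\gamma)d_w+3\gamma r_D$, as required. ∎

## 7 Conclusions

Measured by the number of edges, pairs or sources, the worst-case error for private distances matches the discrepancy lower bound up to logarithmic factors. In these terms, the privacy of the shortest paths themselves costs at most a polylogarithmic factor.

Three questions remain open. For dense graphs under approximate privacy, the optimal exponent of $n$ lies between $1/4$ and $1/3$. Under pure privacy it lies between $1/4$ and $1/2$. Finally, we do not know whether the bounds of Theorems 1 and 2 can be attained in polynomial time.

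## A Proof of the Lower Bound

We prove Proposition 8. The graph is a variant of those in [CPS12, BH23, BDG+24]. The passage from singular values to privacy follows [NTZ13].

**The graph.** The vertices are $(t,y)$ with $0\le t\le\ell$ and $0\le y<2\ell$. At step $t$, join $(t-1,y)$ to $(t,y)$ by a *flat* edge, and to $(t,y+1)$, if it exists, by a *rising* edge. There are $m\le4\ell^2$ edges.

Let $K=\lfloor1/\varepsilon\rfloor$ and $M=2K\ell^2$, and let $p$ be a permutation of $\{1,\dots,\ell\}$. The base weights $w^0$ are $M^2$ on flat edges and $M^2+Mp(t)$ on rising edges at step $t$. The pairs are $((0,y),(\ell,y+i))$ for $0\le y,i<\ell$.

For every $x\in\{0,1\}^m$, the unique shortest path of such a pair under $w^0+Kx$ has $\ell$ edges, and it rises exactly at the steps with $p(t)\le i$. The vector of distances is therefore $A(w^0+Kx)$, where $A$ is the fixed $\ell^2\times m$ incidence matrix of these paths.

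**The spectrum.** Choose $p$ uniformly at random. Fix a row $(y,i)$ and an index $i'$ with $j=|i-i'|\ge1$. Paths with indices $i$ and $i'$ move differently at $j$ random steps, and it is always the same path that rises. They can share edges at both steps $t$ and $t'$ only if none of those $j$ steps lies between $t$ and $t'$. For given $t$, at most one $y'$ gives a shared edge. Hence
$$\mathbb E\sum_{y'}\langle A_{y,i},A_{y',i'}\rangle^2\le\sum_{t,t'}(1-j/\ell)^{|t-t'|}\le2\ell^2/j.$$
For $j=0$ the left side equals $\ell^2$. So some $p$ satisfies $\|AA^T\|_F^2\le\theta\ell^4$, with $\theta=O(\log\ell)$.

The trace of $AA^T$ is $\ell^3$, and eigenvalues below $\ell/2$ contribute at most half of it. By Cauchy–Schwarz, the number $r$ of remaining eigenvalues is at least $\ell^2/(4\theta)$. Let $\Pi$ be the projection onto the corresponding right singular vectors of $A$. Then $\|Ax\|_2^2\ge(\ell/2)\|\Pi x\|_2^2$.

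The restricted invertibility theorem [SS12], applied to an orthogonal projection of rank $r$ in $\mathbb R^m$, gives a set $S$ of at least $\lfloor r/4\rfloor$ coordinates such that $\|\Pi x\|_2^2\ge\frac{r}{4m}\|x\|_2^2$ for all $x$ supported on $S$. Thus $|S|=\Omega(\ell^2/\theta)$, and for such $x$,
$$\|Ax\|_2^2\ge\frac{\ell}{128\,\theta}\|x\|_2^2.$$

**Reconstruction.** Run the mechanism on $w^0+Kx$, with $x$ uniform in $\{0,1\}^S$. Let $\hat x\in\{0,1\}^S$ be any vector whose distances are within $\alpha$ of the output, or zero if there is none. With probability at least $0.9$ we have $\|A(\hat x-x)\|_\infty\le2\alpha/K$, and hence
$$\|\hat x-x\|_2^2\le512\,\theta\,\alpha^2\ell/K^2.$$
If $\alpha\le c_0K\sqrt\ell/\theta$ for a small enough constant $c_0$, this is at most $|S|/100$. A uniformly random bit of $x$ is then guessed incorrectly with probability at most $0.11$.

On the other hand, changing one bit moves the weights by $K$ in $\ell_1$. By group privacy and $\delta\le\varepsilon/100$, the output is $(1,0.03)$-DP with respect to that bit. Any guess of the bit is therefore wrong with probability at least $0.97/(1+e)>0.25$. This contradiction shows that $\alpha=\Omega(\sqrt\ell/(\varepsilon\log\ell))$. ∎
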